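\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{Continuity of optimal maps and two-sided curvature bounds on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a compact Alexandrov space on which the optimal maps for the quadratic cost are continuous is, outside a closed extremal subset, a Riemannian manifold whose curvature is locally bounded on both sides. The same holds for Gromov--Hausdorff limits, collapsed or not, of manifolds satisfying the weak Ma--Trudinger--Wang condition.
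\end{abstract}

\section{Introduction}

This paper is about the regularity of optimal maps on Alexandrov spaces. Let $(X,d)$ be a compact $n$-dimensional Alexandrov space with curvature bounded below, let $\vol$ be its Hausdorff measure, and put $c=d^2/2$. Given two probability measures $\mu$ and $\nu$, Monge's problem asks for a map $T$ which sends $\mu$ to $\nu$ and minimizes $\int c(x,T(x))\,d\mu$. Bertrand \cite{Be}, extending the theorems of Brenier \cite{Br} and McCann \cite{Mc}, proved that if $\mu\ll\vol$, then the optimal plan is unique and is induced by such a map. The next question is whether this map is continuous when the measures are regular.

On closed smooth manifolds the answer is known. Ma, Trudinger and Wang \cite{MTW} introduced a fourth order condition on the cost. Loeper \cite{Lo} showed that its weak form is necessary for continuity and implies nonnegative sectional curvature. Figalli, Rifford and Villani \cite{FRV} showed that continuity also forces the injectivity domains to be convex. The recent preprints \cite{O1,O2} prove that the weak MTW condition is sufficient. This condition involves two derivatives of the curvature tensor, and an Alexandrov space need not have even a bounded curvature tensor. We show that continuity of optimal maps produces one.

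\begin{definition}
We say that $X$ has the \emph{transport continuity property} (TCP) if there is a weakly dense set $\mathcal D$ of probability measures with full support such that any two measures of $\mathcal D$ have an optimal plan induced by a continuous map.
\end{definition}

This holds, for instance, if Bertrand's map is continuous for all positive Lipschitz densities. A point of $X$ is \emph{regular} if its tangent cone is Euclidean, and \emph{singular} otherwise. We write $\Reg(X)$ and $\Sing(X)$ for the corresponding sets, and $\omega_n$ for the volume of the unit ball of $\R^n$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a compact Alexandrov space of dimension $n\ge2$ and curvature $\ge-1$, possibly with boundary. Assume that $X$ has TCP, or that $X$ is a Gromov--Hausdorff limit of closed Riemannian manifolds with TCP. Then:
\begin{enumerate}
\item[(i)] $\Sing(X)$ is a closed extremal subset, and the volume density of $X$ at each singular point is at most $1/2$.
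\item[(ii)] $\Reg(X)$ is a Riemannian manifold. In harmonic coordinates its metric is of class $W^{2,q}\cap C^{1,\alpha}$ for all $q<\infty$ and $\alpha<1$, and its curvature tensor is locally bounded.
\item[(iii)] For each $\theta\in(0,1/2]$ there are $\eps>0$ and $K$, depending only on $n$ and $\theta$, with the following property. If $r\le\eps$ and $\vol B(p,r)\ge(\frac12+\theta)\omega_nr^n$, then the closed ball $\bar B(p,\eps r)$ consists of regular points and is $\mathrm{CAT}(K/r^2)$.
\end{enumerate}
In particular, if $X$ has no proper extremal subset, then it is a closed Riemannian manifold with two-sided curvature bounds.
\end{theorem}

\begin{remark}
Singular points do occur, and the constant $1/2$ is sharp; see Section \ref{last}. We do not prove a converse to the theorem, and we do not describe the internal structure of $\Sing(X)$.
\end{remark}

The second case of the theorem has a geometric motivation. By the results recalled above, the closed manifolds with TCP are those which satisfy the weak MTW condition. They have nonnegative curvature, so the Gromov--Hausdorff limits of those of bounded dimension and diameter are Alexandrov spaces. Villani \cite{Vi1} proved that the MTW condition is stable when the limit is a smooth manifold, and it is natural to ask what the other limits look like. General limits of nonnegatively curved manifolds can have dense singular sets, as convex surfaces show. Theorem \ref{main} says that limits of MTW manifolds behave instead like quotients of manifolds by groups of isometries. No volume bound and no upper curvature bound are assumed along the sequence.

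We end with some related work. Bertrand's theorem has been extended to more singular measures \cite{RS} and to RCD spaces \cite{GRS}, and made quantitative in \cite{HaZ}. None of these results concerns continuity in the space variable. Metric forms of the MTW condition, and of the stronger condition of nonnegative cross-curvature, are studied in \cite{Vi1,LPZ,LTV}. Honda and Zhang \cite{HoZ} show that a positive injectivity radius gives first order regularity of the metric on Alexandrov and RCD spaces. Here the injectivity radius bound is a conclusion, and the main point is the second order estimate, which does not follow from such a bound.

Section \ref{prelim} collects the facts about Alexandrov spaces that we need. Section \ref{convex} proves (i), and Section \ref{curv} proves (ii) and (iii). Each of these two sections begins with a sketch. The last section gives examples and a local version.

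\section{Background on Alexandrov spaces}\label{prelim}

Geodesics are minimizing and have constant speed. The letter $C$ denotes constants depending only on $n$. Let $T_x$ be the tangent cone at $x$, with $\langle v,w\rangle=|v||w|\cos\angle(v,w)$. Let $\Log_xy\subset T_x$ be the set of initial vectors of geodesics $[0,1]\to X$ from $x$ to $y$. We put
\[
\Seg(x)=\bigcup_{y\in X}\Log_xy,\qquad \Seg^\circ(x)=\{sv:\ v\in\Seg(x),\ 0\le s<1\},
\]
and write $\exp_x:\Seg(x)\to X$ for the endpoint map. We also write $d_q=d(q,\cdot)$. The following facts are standard \cite{BGP,AKP,Pe2}.

\begin{lemma}\label{basic}
Let $X$ be compact with curvature $\ge-1$.
\begin{enumerate}
\item[(a)] $\Seg(x)$ is compact and star-shaped, and its directions are dense among all directions at $x$. If $v\in\Seg^\circ(x)$, then $\Log_x\exp_xv=\{v\}$. For $r\le2$, the map $\exp_x$ is $(1+Cr^2)$-Lipschitz on vectors of length at most $r$.
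\item[(b)] The differential of $c(\cdot,y)$ at $x$ is $w\mapsto-\max\{\langle v,w\rangle: v\in\Log_xy\}$.
\item[(c)] For $r\le2$ and any geodesic $\gamma$ in $B(y,r)$, we have $c(\gamma,y)''\le(1+Cr^2)|\gamma'|^2$. Away from $y$, we have $(d_y\circ\gamma)''\le C|\gamma'|^2/d_y$ there.
\item[(d)] For $p\ne q$, the gradient $\nabla_pd_q\in T_p$ satisfies $\mathrm d_pd_q(w)\le\langle\nabla_pd_q,w\rangle$ for all $w$, with equality for $w=\nabla_pd_q$. Its norm is lower semicontinuous in $p$.
\end{enumerate}
\end{lemma}

The \emph{density} at $x$ is $\lim_{r\to0}\vol B(x,r)/(\omega_nr^n)$. It is lower semicontinuous and at most $1$, and it equals $1$ exactly at regular points. These points are dense \cite{BGP,OS}. Petrunin \cite{Pe1} proved that the tangent cones at the interior points of a geodesic are all isometric. With the semicontinuity of the density, this gives the next lemma.

\begin{lemma}\label{interior}
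The interior points of a geodesic issuing from a regular point are regular.
\end{lemma}

\begin{definition}[\cite{PP,Pe2}]
A closed set $E\subset X$ is \emph{extremal} if $\nabla_pd_q=0$ whenever $q\notin E$ and $p\in E$ is a local minimum point of $d_q|_E$.
\end{definition}

\section{Continuous optimal maps and the singular set}\label{convex}

We first show that continuity makes certain contact sets connected. At a regular point, we deduce that $\Seg(x)$ is convex and that Loeper's maximum principle holds. These two steps adapt arguments known on smooth manifolds \cite{Lo,FRV}, \cite[Chapter 12]{Vi2}. A convex set which fills more than half of a ball contains the centre in its interior. So geodesics extend wherever the density exceeds $1/2$, and this leads to (i).

\subsection{Connected contact sets}

Call a triple $(x,y_0,y_1)$ \emph{connected} if there is a compact connected set $Y$, containing $y_0$ and $y_1$, such that
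\begin{equation}\label{conn}
c(z,y)-c(x,y)\ \ge\ \min_{i=0,1}\big(c(z,y_i)-c(x,y_i)\big)\qquad(z\in X,\ y\in Y).
\end{equation}

\begin{lemma}\label{contact}
Assume that $X$ has TCP. Let $x$ be regular and $v_0,v_1\in\Seg^\circ(x)$. Then the triple $(x,\exp_xv_0,\exp_xv_1)$ is connected.
\end{lemma}

\begin{proof}
We may assume $v_0\neq v_1$. Put $y_i=\exp_xv_i$, $\psi_i=c(\cdot,y_i)-c(x,y_i)$ and $\psi=\min(\psi_0,\psi_1)$. For a function $\phi$, write
\[
\partial^c\phi=\{(x',y):\ \phi(z)-\phi(x')\le c(z,y)-c(x',y)\text{ for all }z\}.
\]
Let $\mu$ be the normalized volume. Let $F=y_0$ on $\{\psi_0\le\psi_1\}$ and $F=y_1$ elsewhere. The plan $\pi=(\mathrm{Id},F)_\sharp\mu$ is concentrated on $\partial^c\psi$, so it is optimal. By \cite{Be}, it is the only optimal plan between its marginals. The differential of $\psi_0-\psi_1$ at $x$ is linear and nonzero, so this function takes both signs in every neighbourhood of $x$. Hence $(x,y_0)$ and $(x,y_1)$ belong to $\supp\pi$.

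Choose $\mu_k,\nu_k\in\mathcal D$ converging to $\mu$ and $F_\sharp\mu$. Let $T_k$ be continuous optimal maps, and let $\phi_k$ be Kantorovich potentials with $\phi_k(x)=0$. As $\mu_k$ has full support, the whole graph of $T_k$ lies in $\partial^c\phi_k$. By stability and uniqueness, the corresponding plans converge to $\pi$. The $\phi_k$ are uniformly Lipschitz, so we may assume that they converge uniformly to a function $\phi$. Then $\supp\pi\subset\partial^c\phi$.

For each $z$, there is an $i$ such that $(z,y_i)\in\supp\pi$ and $\psi(z)=\psi_i(z)$. Both $(z,y_i)$ and $(x,y_i)$ are then in $\partial^c\phi$, which gives $\phi(z)=\psi_i(z)$. Thus $\phi=\psi$.

If $r_k\to0$ slowly enough, the connected sets $T_k(\bar B(x,r_k))$ contain points converging to $y_0$ and to $y_1$. A Hausdorff limit $Y$ of a subsequence of these sets is compact and connected, and $\{x\}\times Y\subset\partial^c\psi$. This is \eqref{conn}.
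\end{proof}

\subsection{Convexity and the maximum principle}

\begin{proposition}\label{loeper}
Let $x$ be regular. Assume that $(x,\exp_xv_0,\exp_xv_1)$ is connected for all $v_0,v_1\in\Seg^\circ(x)$. Then $\Seg(x)$ is convex. Moreover, for all $z\in X$, $v_0,v_1\in\Seg(x)$ and $v\in[v_0,v_1]$,
\begin{equation}\label{LMP}
c(x,\exp_xv)-c(z,\exp_xv)\le\max_{i=0,1}\big(c(x,\exp_xv_i)-c(z,\exp_xv_i)\big).
\end{equation}
\end{proposition}

\begin{proof}
Write $S=\Seg(x)$. Take $v_0,v_1\in\Seg^\circ(x)$ with $|v_0|\le|v_1|$, and let $Y$ be as in \eqref{conn}. Differentiating \eqref{conn} at $z=x$ gives $\langle v,w\rangle\le\max_i\langle v_i,w\rangle$ for all $w\in T_x$, $y\in Y$ and $v\in\Log_xy$. Hence
\begin{equation}\label{inseg}
\Log_xy\subset[v_0,v_1]\qquad(y\in Y).
\end{equation}
On $Y$, the function $d_x$ takes every value in $(|v_0|,|v_1|]$. Each of these values is the norm of only one point of $[v_0,v_1]$, so that point lies in $S$. As $S$ is closed, we obtain: if $a,b\in S$ and $|a|\le|b|$, then every $v\in[a,b]$ with $|v|>|a|$ lies in $S$.

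It follows that the two ends of any component of $[a,b]\setminus S$ have the same norm. Such a component therefore contains the point of $[a,b]$ nearest to $0$. We have proved:
\begin{quote}
$(*)$ a segment with ends in $S$ is contained in $S$ as soon as its point nearest to $0$ is in $S$.
\end{quote}

Let $a,b\in S$ be linearly independent, and let $\Delta=\conv\{0,a,b\}$. Let $s$ be the largest number in $[0,1]$ with $s\Delta\subset S$. We claim that $s=0$ or $s=1$.

Suppose $0<s<1$. Then points $w\in\Delta\setminus S$ accumulate at some $w_0\in[sa,sb]$. Since $w_0/s\in[a,b]$, we may assume $\langle w_0,b\rangle>|w_0|^2$. For $w$ close to $w_0$, the ray from $b$ through $w$ meets $[0,a]$ at a point $a_w$. By the last inequality, the foot of the perpendicular from $0$ to this ray lies beyond $w$, at a distance from $w$ bounded below. Consider the linear function equal to $1$ at $a$ and $b$. It decreases along the ray at a rate bounded below, and its value at $w$ tends to $s$. So, for $w$ close to $w_0$, the point of $[a_w,b]$ nearest to $0$ is either $a_w$ or a point of $s\Delta$. By $(*)$ we get $w\in S$, a contradiction. This proves the claim.

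If $\langle a,b\rangle>0$ and $t>0$ is small, then $(*)$ applies to $[ta,b]$. Hence $s>0$, and so $s=1$. By induction, $S$ contains the convex hull of any finite family of its vectors with pairwise positive scalar products. The directions of $S$ are dense, so every unit vector is interior to the cone spanned by such a family. By compactness, $S$ is a neighbourhood of $0$. Therefore $s>0$ for all $a,b$, and $S$ is convex.

Finally, let $v_0,v_1\in\Seg^\circ(x)$. Now $[v_0,v_1]\subset\Seg^\circ(x)$, so $\exp_x$ maps this segment homeomorphically onto an arc. By \eqref{inseg}, $Y$ is a connected subset of the arc containing both ends, so it is the whole arc. Thus \eqref{conn} gives \eqref{LMP}. The general case follows by continuity.
\end{proof}

The conclusions of Proposition \ref{loeper} hold at every regular point in both cases of Theorem \ref{main}. In the first case, this follows from Lemma \ref{contact}. In the second case, apply the first to the approximating manifolds. By \eqref{LMP}, all their triples are connected. Taking Hausdorff limits of the sets $Y$, we see that all triples of $X$ are connected. From now on, we use only the conclusions of Proposition \ref{loeper}.

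\subsection{The singular set}

\begin{lemma}\label{extend}
For each $\theta\in(0,1/2]$ there is $\eps_0=\eps_0(n,\theta)>0$ with the following property. If $r\le\eps_0$ and $\vol B(p,r)\ge(\frac12+\theta)\omega_nr^n$, then every $x\in B(p,\eps_0r)$ is regular, and $\Seg(x)$ contains the closed ball of radius $\eps_0r$ about $0$.
\end{lemma}

\begin{proof}
Let $x\in B(p,\eps_0r)$ be regular, and put $\rho=(1+\eps_0)r$. For small $\eps_0$, Lemma \ref{basic}(a) shows that $\Seg(x)$ fills at least the fraction $\frac12+\frac\theta2$ of the ball of radius $\rho$ in $T_x$. Suppose that this convex set misses a vector of length at most $2\eps_0r$. Then it lies in a half-space $\{\langle v,e\rangle\le2\eps_0r\}$ with $|e|=1$. This half-space fills at most the fraction $\frac12+C\eps_0$ of the same ball, which is impossible for small $\eps_0$.

So every geodesic from $x$ extends to length $2\eps_0r$. Every other point of $B(p,\eps_0r)$ is interior to such a geodesic, and is regular by Lemma \ref{interior}.
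\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Lemma \ref{extend}, a point of density greater than $1/2$ has a neighbourhood of regular points. Hence $\Sing(X)$ is closed, and its points have density at most $1/2$.

Let $q$ be regular, and let $p$ be a local minimum point of $d_q$ on $\Sing(X)$. Suppose that $\nabla_pd_q=\beta e$ with $\beta>0$ and $|e|=1$. By Lemma \ref{basic}(b) and (d), the direction $\xi$ of a geodesic from $p$ to $q$ satisfies $\langle\xi,e\rangle\le-\beta$. Choose a point $z$ joined to $p$ by a unique geodesic whose direction $\eta$ makes an angle less than $\beta/4$ with $e$. Then $\mathrm d_pd_z(\xi)=-\langle\eta,\xi\rangle\ge3\beta/4$.

Let $x_r$ be a maximum point of $d_z$ on $\bar B(p,r)$. Along a sequence $r\to0$, the points $x_r$ converge after rescaling by $1/r$ to some $w\in T_p$. We have $|w|\le1$ and $-\langle\eta,w\rangle\ge3\beta/4$. Thus $\mathrm d_pd_q(w)\le\beta\langle e,w\rangle\le-\beta^2/2$. For small $r$ in this sequence we get $d_q(x_r)<d_q(p)$, so $x=x_r$ is regular.

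Let $u\in\Log_xp$ and $Q=\conv\Log_xz$. By Proposition \ref{loeper}, $Q\subset\Seg(x)$. The set $Q$ meets the ray $\{tu:t\ge0\}$. Otherwise there would be a vector $w'$ with $\langle u,w'\rangle>0$ and $\max_{v\in Q}\langle v,w'\rangle<0$. Moving from $x$ in a direction close to $w'$ would decrease $d_p$ and increase $d_z$, against the choice of $x$.

By Lemma \ref{basic}(d), $|\nabla_xd_z|\ge\beta/2$ for small $r$. Hence all vectors of $Q$ have length at least $\beta\,d(x,z)/2>r\ge|u|$. So $tu\in\Seg(x)$ for some $t>1$. This makes $p$ an interior point of a geodesic issuing from $x$, and contradicts Lemma \ref{interior}.
\end{proof}

\section{The upper curvature bound}\label{curv}

By Lemma \ref{extend} and rescaling, we may work under the following hypothesis.
\begin{quote}
(H) $X$ has curvature $\ge-1$. Every $x\in B(p,1)$ is regular, $\Seg(x)$ contains the closed unit ball, and \eqref{LMP} holds at $x$.
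\end{quote}
In this section, ``near $p$'' means in a ball about $p$ whose radius depends only on $n$. Euclidean balls are written $\B_r(x)$, and $\B_r=\B_r(0)$.

The proof has four steps. We first find a chart in which the metric is Lipschitz and the curvature is a measure. Next, we turn \eqref{LMP} into a linear inequality for the metric tensor, with a quadratic error. We then show that this inequality gives a nonlocal maximum principle for the scalar curvature: its average on a small ball cannot be much larger than its averages on larger balls nearby. Finally, we iterate this over all scales. The iteration is done twice, the second time in harmonic coordinates.

\subsection{A Lipschitz chart}

An \emph{admissible chart of class $\alpha\in\{0,\frac12\}$} is a bi-Lipschitz chart near $p$ with the following properties, all bounds depending only on $n$:
\begin{itemize}
\item the distance is locally that of a uniformly elliptic metric $g$, which is Lipschitz if $\alpha=0$ and $C^{1,1/2}$ if $\alpha=\frac12$;
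\item geodesics satisfy $|\gamma''|\le C|\gamma'|^2$;
\item taking initial velocities identifies $T_x$ isometrically with $(\R^n,g(x))$.
\end{itemize}
The next lemma uses the distance coordinates of \cite{OS} and the extension argument of \cite{AC}; compare \cite{HoZ}.

\begin{lemma}\label{chart}
Under \emph{(H)}, there is an admissible chart of class $0$.
\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis of $T_p$, and put $a_i=\exp_p(e_i/2)$ and $f_i=d_{a_i}$. For $x$ near $p$, extend the geodesic from $a_i$ through $x$ to a point $b$ with $d(a_i,b)=1$. Then $f_i\ge1-d_b$, with equality at $x$. By Lemma \ref{basic}(c), it follows that $|(f_i\circ\gamma)''|\le C|\gamma'|^2$ along geodesics near $p$. So every combination $f=\sum t_if_i$ with $|t_i|\le1$ satisfies
\begin{equation}\label{taylor}
f(\exp_xv)=f(x)+\langle\nabla_xf,v\rangle+O(|v|^2).
\end{equation}

Let $x,y$ be near $p$, let $u\in\Log_xy$, and put $\ell=|u|$. Choose a unit vector $v$ with $\langle\nabla_xf,v\rangle=|\nabla_xf|$, and let $y'=\exp_x(u+\ell v)$. Then $f(y')-f(y)=\ell|\nabla_xf|+O(\ell^2)$, while $d(y,y')\le\ell(1+C\ell^2)$. Applying \eqref{taylor} at $y$, we get $|\nabla_yf|\ge|\nabla_xf|-C\ell$. Thus $|\nabla f|$ is Lipschitz. By polarization, so are the functions $g^{ij}=\langle\nabla f_i,\nabla f_j\rangle$.

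Since $g^{ij}(p)=\delta^{ij}$, formula \eqref{taylor} shows that $\Phi=(f_1,\dots,f_n)$ is bi-Lipschitz near $p$, and that
\[
|\Phi(y)-\Phi(x)|_{g(x)}=d(x,y)\big(1+O(d(x,y))\big).
\]
Hence $g$ computes lengths. The ball $B(p,1)$ is homeomorphic to a Euclidean ball through $\exp_p$, so $\Phi$ is open by invariance of domain.
\end{proof}

\subsection{Linearization}

For a field $h$ of symmetric bilinear forms, put
\[
c_h(x,y)=\frac12\int_0^1h_{x+t(y-x)}(y-x,y-x)\,dt .
\]
Let $\dot R(h)$ be the linearization of the curvature tensor at the Euclidean metric $I$. It is a second order operator with constant coefficients. Our sign convention makes $R(\xi,\eta,\eta,\xi)$ the sectional curvature. For a uniformly elliptic metric $g$, the coordinate formula for the $(4,0)$ curvature tensor reads
\begin{equation}\label{Rm}
\Rm(g)=\dot R(g)+O(|\partial g|^2).
\end{equation}
This formula defines $\Rm(g)$ as a distribution when $g$ is Lipschitz. By mollification, this distribution is a tensor under smooth changes of coordinates.

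For smooth $h$, and with $v=y-x$, set
\[
A_h(x,y;\xi)=\int_0^1(1-t)^2\,\dot R(h)_{x+tv}(\xi,v,v,\xi)\,dt .
\]
Consider the metric $I+\tau h$. Its cost is $\frac12|x-y|^2+\tau c_h+O(\tau^2)$. By the second variation formula, the covariant Hessian of this cost in $x$, in the direction $\xi$, is $|\xi|^2+\tau h_x(\xi,\xi)-\tau A_h+O(\tau^2)$. To first order in $\tau$, the coordinate Hessian differs from it by a term which is affine in $y$. Therefore
\begin{equation}\label{T}
T_h(x,y;\xi,\eta):=-\partial^2_{x,\xi}\partial^2_{y,\eta}c_h(x,y)=\partial^2_{y,\eta}A_h(x,y;\xi).
\end{equation}
In particular, $T_h(x,x;\xi,\eta)=\frac23\dot R(h)_x(\xi,\eta,\eta,\xi)$. We write $\Box_{\xi,\eta}$ for the centred second difference in $x$ with step $\xi$, composed with the centred second difference in $y$ with step $\eta$.

Suppose that, on a Euclidean ball in a chart, $g$ is $\lambda$-Lipschitz and geodesics satisfy $|\gamma''|\le\lambda|\gamma'|^2$, where $\lambda\le C$. A short geodesic from $x$ to $y$ is then of the form $x+t(y-x)+\zeta(t)$, with $\zeta(0)=\zeta(1)=0$ and $|\zeta|+|\zeta'|\le C\lambda|x-y|^2$. Insert this in the energy and use $\int\zeta'=0$. We obtain
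\begin{equation}\label{lin}
c(x,y)=c_g(x,y)+O(\lambda^2|x-y|^4),\qquad \exp_xv=x+v+O(\lambda|v|^2).
\end{equation}

\begin{lemma}\label{measure}
In an admissible chart, $\Rm(g)$ is a measure. There is a constant $C_0$ such that, near $p$, the measure $\m=(\mathrm{Scal}_g+C_0)\vol$ has mass at most $C$ and satisfies $|\Rm(g)|+\vol\le C\m$.
\end{lemma}

\begin{proof}
Let $|\xi|=|\eta|=\delta$ be small. The geodesic midpoint of $x-\eta$ and $x+\eta$ is $w=x+O(\delta^2)$. For $z=x\pm\xi$, Lemma \ref{basic}(c) and the triangle inequality give
\begin{align*}
c(z,x+\eta)+c(z,x-\eta)-2c(z,w)&\le\tfrac12c(x+\eta,x-\eta)+C\delta^4\\
&\le c(x,x+\eta)+c(x,x-\eta)+C\delta^4 .
\end{align*}
The function $c_{g-g(x)}$ is $C\delta^2$-Lipschitz on $\B_{2\delta}(x)^2$. Together with \eqref{lin}, this gives
\[
\sum_\pm c(x\pm\xi,w)=\sum_\pm c(x\pm\xi,x)+O(\delta^4).
\]
Adding the inequalities for the two values of $z$, we find $\Box_{\xi,\eta}c_g(x,x)\le C\delta^4$.

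This inequality is linear in $g$, so it survives mollification. Letting $\delta\to0$ and using \eqref{T}, we see that the sectional curvatures of $\dot R(g)$ are at least $-C$ in the sense of distributions. A curvature tensor is determined by its sectional curvatures. When these are nonnegative, its norm is controlled by its scalar curvature with respect to any uniformly elliptic metric. With \eqref{Rm}, this shows that $\Rm(g)$ is a measure and gives the stated inequality. The mass bound follows by testing the Euclidean scalar curvature of $\dot R(g)$ against a cutoff function.
\end{proof}

Fix a point near $p$ in an admissible chart of class $\alpha$. By an affine change of coordinates, make it the origin and arrange $g(0)=I$. If $\alpha=\frac12$, also make a quadratic change so that $\partial g(0)=0$. We call these \emph{normalized coordinates}. For small $D$, formula \eqref{lin} holds on $\B_{100D}$ with
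\[
\lambda=CD^\alpha .
\]
When $\alpha=\frac12$, the bound on $\gamma''$ comes from the geodesic equation. Put $h=g-I$. Then $c_h$ is $C\lambda D^2$-Lipschitz on $\B_{100D}^2$.

\begin{lemma}\label{diff}
In normalized coordinates, let $x,y\in\B_{3D}$. Let $\xi$ and $\eta$ be orthogonal vectors of length $\delta$, with $C\lambda D^2\le\delta\le D$. Then
\[
\Box_{\xi,\eta}c_h(x,y)\le C\lambda^2D^4 .
\]
\end{lemma}

\begin{proof}
Put $F(z,y')=c(x,y')-c(z,y')$. By \eqref{lin},
\begin{equation}\label{F}
F(z,y')=\langle z-x,y'\rangle+\tfrac12(|x|^2-|z|^2)+c_h(x,y')-c_h(z,y')+O(\lambda^2D^4).
\end{equation}
For $z=x\pm\xi+s\eta$ with $|s|\le1$, this gives
\[
F(z,y+\eta)-F(z,y-\eta)=2s\delta^2+O(\lambda D^2\delta).
\]
By the intermediate value theorem, there are points $z_\pm=x\pm\xi+O(\lambda D^2)$ with $F(z_\pm,y+\eta)=F(z_\pm,y-\eta)$.

Let $w$ be the image under $\exp_x$ of the midpoint of $\Log_x(y+\eta)$ and $\Log_x(y-\eta)$. By \eqref{lin}, $w=y+\zeta$ with $|\zeta|\le C\lambda D^2$. Inequality \eqref{LMP} gives
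\[
2F(z_\pm,w)\le F(z_\pm,y+\eta)+F(z_\pm,y-\eta).
\]
Insert \eqref{F}. In the terms containing $c_h$, replace $w$ by $y$ and $z_\pm$ by $x\pm\xi$. This costs $O(\lambda^2D^4)$. Adding the inequalities for the two signs, we get
\[
2\langle z_++z_--2x,\zeta\rangle\le-\Box_{\xi,\eta}c_h(x,y)+C\lambda^2D^4 .
\]
The left side is $O(\lambda^2D^4)$.
\end{proof}

\subsection{A nonlocal maximum principle}

The next lemma is a statement about tensors on Euclidean space.

\begin{lemma}\label{nonlocal}
Let $h$ be smooth on $\B_{2D}$. Assume that $|\dot R(h)|\le M$, and that $T_h(x,y;\xi,\eta)\ge-M$ for all $x,y\in\B_{2D}$ and all orthonormal $\xi,\eta$. Let $S$ be the scalar curvature of $\dot R(h)$, and let $S_t(x)$ be its average on $\B_t(x)$. Then, for $0<t_0\le D/4$,
\[
S(0)\le\sup\{S_t(x):\ |x|\le D,\ t_0\le t\le2t_0\}+C\,\frac{t_0}{D}\,M .
\]
\end{lemma}

\begin{proof}
By scaling, we may assume $D=1$. Let $x_0$ maximize $S(x)-C_1M|x|^2$ on $\bar\B_1$. If $C_1=C_1(n)$ is large, then $|x_0|\le\frac12$. Moreover,
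\begin{equation}\label{max}
S(0)\le S(x_0),\qquad S(x_0)-S_t(x_0)\ge-C_1Mt^2\quad(t\le\tfrac12).
\end{equation}
Move the origin to $x_0$ and average $h$ over $O(n)$. This preserves the hypotheses on $\B_1$, and it does not change $S(x_0)$ or $S_t(x_0)$.

On the plane spanned by $e_1$ and $e_2$, the function $k=\dot R(h)(e_1,e_2,e_2,e_1)$ is now smooth and radial. Take $x=-e_1/2$. For $v$ and $\xi$ in this plane,
\[
A_h(x,x+v;\xi)=(\xi\wedge v)^2\,b(v),\qquad b(v)=\int_0^1(1-t)^2k(|x+tv|)\,dt .
\]
At $v=e_1$, symmetry gives $\partial_2b=\partial_1\partial_2b=0$. The formula
\[
b(se_1)=s^{-3}\int_0^s(s-\tau)^2k(|\tau-\tfrac12|)\,d\tau
\]
shows that $b$, $\partial_1b$ and $\partial_1^2b$ are $O(M)$ there. Now use the hypothesis on $T_h$ and \eqref{T}, with $\xi=(e_1+e_2)/\sqrt2$ and $\eta=(e_2-e_1)/\sqrt2$. We obtain
\[
-CM\le\partial_2^2b(e_1)=2\int_0^{1/2}(\tfrac14-r^2)^2\,\frac{k'(r)}r\,dr .
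\]
Since $k(r)-k(0)=O(r^2)$, an integration by parts yields
\begin{equation}\label{k}
\int_0^{1/2}\frac{k(r)-k(0)}{r^2}\,dr\ge-CM .
\end{equation}

Put $a(r)=S_r(x_0)/(n(n-1))$. The linearized Ricci curvature in the radial direction is $(n-1)k$. By the Bianchi identity, the tensor $\Ric-\frac12S\,I$ of $\dot R(h)$ is divergence free. Contracting it with the position vector and integrating over $\B_r$ gives $k=a+\frac12ra'$. A second integration by parts turns \eqref{k} into
\[
\int_0^{1/2}\frac{S(x_0)-S_t(x_0)}{t^2}\,dt\le CM .
\]
By \eqref{max}, the integrand is at least $-C_1M$. So its integral over $[t_0,2t_0]$ is also at most $CM$. Hence $S(x_0)-S_t(x_0)\le Ct_0M$ for some $t$ in this interval.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{iterate}
Assume \emph{(H)}, and fix an admissible chart of class $\alpha$. For $x$ near $p$ and small $s$,
\[
\m(B(x,s))\le Cs^{\,n-2/5}\ \text{ if }\alpha=0,\qquad \m(B(x,s))\le Cs^n\ \text{ if }\alpha=\tfrac12 .
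\]
\end{proposition}

\begin{proof}
Fix a small $\rho=\rho(n)$ and a much smaller $r_1=r_1(n)$. For $r\le2r_1$, define
\[
N(r)=\sup\Big\{\frac{\m(B(x,s))}{\omega_ns^n}:\ r\le s\le\rho,\ d(p,x)\le\rho+\sqrt r\Big\}.
\]
By Lemma \ref{measure}, $N\le C$ on $[r_1,2r_1]$. Put $\epsilon=1/100$. We shall prove that, for $r\le r_1$,
\begin{equation}\label{rec}
N(r)\le(1+Cr^\epsilon)\,N(2r)+C\,r^{2\alpha(1-2\epsilon)-36\epsilon}.
\end{equation}
The last exponent is $-0.36$ for $\alpha=0$ and $0.62$ for $\alpha=\frac12$. The product of the factors $1+Cr^\epsilon$ over dyadic scales converges. So \eqref{rec} implies the proposition.

To prove \eqref{rec}, it suffices to consider a ball $B(x,s)$ with $r\le s\le2r$ and $d(p,x)\le\rho+\sqrt r$. Use normalized coordinates at $x$, and the scales
\[
\delta=r^{1+7\epsilon},\qquad\sigma=r^{1+\epsilon},\qquad t_0=r^{1-\epsilon},\qquad D=r^{1-2\epsilon}.
\]
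On $\B_{100D}$, distances and volumes are Euclidean up to factors $1+O(D)$. Since $D\ll\sqrt r$, all points of this ball are allowed as centres in the definition of $N(2r)$. Write $N=N(2r)$.

Choose a smooth radial probability density $\kappa$ which is constant on $\B_{s(1+r^\epsilon)}$, is supported in $\B_{s(1+2r^\epsilon)}$, and satisfies $|\partial^j\kappa|\le Cr^{-n}\sigma^{-j}$ for $j\le3$. Let $\bar h=h*\kappa$. By Lemma \ref{measure} and \eqref{Rm},
\[
|\partial^j\dot R(\bar h)|\le CN\sigma^{-j}\qquad\text{on }\B_{3D},\quad j\le3 .
\]
By \eqref{T}, for unit vectors $\xi$ and $\eta$, the function $T_{\bar h}(\cdot,\cdot\,;\xi,\eta)$ therefore has Lipschitz constant at most $CND^2\sigma^{-3}=CN/\delta$.

The inequality of Lemma \ref{diff} is linear in $h$, so it passes to $\bar h$. The quantity $-\delta^{-4}\,\Box_{\delta\xi,\delta\eta}c_{\bar h}(x',y')$ is an average of $T_{\bar h}$ over points within distance $2\delta$ of $(x',y')$. Consequently $\bar h$ satisfies the hypotheses of Lemma \ref{nonlocal} with
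\[
M=C\big(N+\lambda^2(D/\delta)^4\big)=C\big(N+\lambda^2r^{-36\epsilon}\big).
\]

Let $S$ be the scalar curvature of $\dot R(\bar h)$. By \eqref{Rm} and $g=I+O(D)$,
\[
S+C_0=\m*\kappa+O(DN+\lambda^2)\qquad\text{on }\B_{2D}.
\]
The choice of $\kappa$ gives
\[
\frac{\m(B(x,s))}{\omega_ns^n}\le(1+Cr^\epsilon)\,(\m*\kappa)(0).
\]
For $|y|\le D$ and $t_0\le t\le2t_0$, the average of $\m*\kappa$ on $\B_t(y)$ is at most
\[
\frac{\m(\B_{t+3r}(y))}{\omega_nt^n}\le(1+Cr^\epsilon)N .
\]
Since $t_0/D=r^\epsilon$, Lemma \ref{nonlocal} now gives
\[
\frac{\m(B(x,s))}{\omega_ns^n}\le(1+Cr^\epsilon)N+C\lambda^2r^{-36\epsilon}.
\]
As $\lambda=CD^\alpha$, this proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
Assume (H), and start with the chart of Lemma \ref{chart}. Let $g_\tau$ be mollifications of $g$. They are uniformly Lipschitz. By Proposition \ref{iterate} and \eqref{Rm}, they satisfy
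\[
\int_{\B_s(x)}|\Rm(g_\tau)|\le Cs^{\,n-2/5}
\]
for $x$ near $p$ and all small $s$, uniformly in $\tau$.

On a small ball about $p$, solve the Dirichlet problems for $g_\tau$-harmonic functions equal to the coordinates on the boundary. By the $W^{2,q}$ estimates \cite[Chapter 9]{GT}, we obtain harmonic charts near $p$ which are uniformly bi-Lipschitz and uniformly bounded in $W^{2,q}$, for each $q<\infty$. In these charts $g_\tau$ is bounded in $W^{1,q}$, and it satisfies \cite{DK}
\begin{equation}\label{harm}
\partial_a\big(g_\tau^{ab}\,\partial_b(g_\tau)_{ij}\big)=-2\Ric(g_\tau)_{ij}+O(|\partial g_\tau|^2).
\end{equation}
Taking $q$ large, we see that the right side has $L^1$ norm at most $Cs^{\,n-2/5}$ on balls of radius $s$. The gradient of the Newtonian potential of its restriction to a fixed ball is therefore bounded in $C^{1/2}$. So the right side is the divergence of a field bounded in $C^{1/2}$. The Schauder estimate \cite[Theorem 8.32]{GT} bounds $g_\tau$ in $C^{1,1/2}$ near $p$.

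Let $\tau\to0$. A subsequence of the charts converges in $C^1$ to a harmonic chart in which $g$ is $C^{1,1/2}$. Geodesics of a $C^1$ metric satisfy the geodesic equation, and a $C^1$ change of chart acts linearly on velocities. So this chart is admissible of class $\frac12$.

Apply Lemma \ref{measure} and Proposition \ref{iterate} in the new chart. They give $\m\le C\vol$, hence $|\Rm(g)|\le C$ near $p$. Equation \eqref{harm} holds for $g$ in the sense of distributions, and its right side is now bounded. Thus $g\in W^{2,q}\cap C^{1,\alpha}$ for all $q<\infty$ and $\alpha<1$. Harmonic charts are compatible by elliptic regularity. As Lemma \ref{extend} applies at every regular point, this proves (ii).

Finally, mollify $g$ in the harmonic chart. By \eqref{Rm}, the resulting smooth metrics have curvature bounded by $C$. They are uniformly bi-Lipschitz to the Euclidean metric, so their injectivity radius near $p$ is bounded below \cite{CGT}. Closed balls about $p$ of a definite radius are therefore convex and $\mathrm{CAT}(C)$. This passes to the limit. Scaling back gives (iii).
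\end{proof}

\section{Examples and a local version}\label{last}

Convex bodies in $\R^n$ have TCP, by Caffarelli's boundary regularity theorem \cite{Ca}. Their singular set is the boundary, and the density equals $1/2$ at its smooth points.

Flat tori have TCP \cite{CE}, and so do their quotients by finite groups of isometries. Indeed, lift two smooth positive densities to the torus. The optimal map between the lifts is equivariant, by uniqueness. It descends to a continuous map, which is optimal because every plan on the quotient lifts to a plan of the same cost.

The quotient of a flat $2$-torus by $x\mapsto-x$ has no boundary and has four singular points of density $1/2$. It is also the collapsed limit of the flat mapping tori of this involution, as the base circle shrinks. So the constant $1/2$ is sharp in both cases of Theorem \ref{main}.

In the other direction, consider a closed convex surface in $\R^3$. Suppose that it has a vertex of total angle greater than $\pi$, or a regular point near which its curvature is unbounded. Then there are positive Lipschitz densities on it whose optimal map has no continuous representative. Moreover, the surface is not a limit of weak MTW manifolds of any dimensions.

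The proof of Lemma \ref{contact} uses the continuity of the maps $T_k$ only near $x$, and the later arguments use Proposition \ref{loeper} only near $p$. Theorem \ref{main} therefore has a local form. Suppose that the optimal maps between the measures of $\mathcal D$ are continuous on a fixed open set $U$. Then $\Reg(X)\cap U$ is open and satisfies (ii), the density and extremality statements of (i) hold at the points of $\Sing(X)\cap U$, and (iii) holds whenever $B(p,r)\subset U$.

\end{document}
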